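\documentclass[reqno,12pt,a4paper]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb,enumitem}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}
\setenumerate{leftmargin=*,label=\textup{(\alph*)}}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{Z}_{\geq0}}
\newcommand{\apt}{\mathbb{A}}
\newcommand{\fg}{\bar{\mathfrak g}}
\newcommand{\fh}{\bar{\mathfrak h}}
\newcommand{\ah}{\mathfrak h}
\newcommand{\al}{\mathfrak l}
\newcommand{\am}{\mathfrak m}
\newcommand{\ak}{\mathfrak k}
\newcommand{\rlat}{\mathsf Q}
\newcommand{\frlat}{\bar{\mathsf Q}}
\newcommand{\cW}{\mathcal W}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\sfS}{\mathsf S}
\newcommand{\vac}{\mathbf 1}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\wt}{wt}
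\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Wh}{Wh}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{definition}{Definition}

\begin{document}

\title[Projective weight modules]{Projective weight modules over quasi-lisse affine vertex algebras and W-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study weight modules with finite-dimensional weight spaces, not necessarily of positive energy, over simple affine vertex algebras and simple affine W-algebras. Whenever such an algebra is quasi-lisse, its finitely generated weight modules are shown to have finite length, and its simple weight modules to have projective covers and injective hulls of finite length. The type, the nilpotent element and the non-critical level are arbitrary. The proof rests on a convexity theorem, valid for every simple strongly finitely generated vertex operator algebra, which reduces the problem to twisted Zhu algebras.
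\end{abstract}

\maketitle

\section{Introduction}

\emph{Relaxed highest weight modules} and their spectral flows supply the simple objects of logarithmic conformal field theories with affine symmetry. Their characters enter the standard Verlinde formula \cite{CR}. For cuspidal top spaces in type $A$, Kawasetsu \cite{K} computed these characters in terms of minimal W-algebras. Characters, however, do not see how simple modules are glued together. The logarithmic modules of such a theory are expected to be projective covers in the category of \emph{weight modules}, and typically no spectral flow of them has positive energy. It is therefore a basic problem to decide whether projective covers exist.

For lisse vertex operator algebras they do, by a theorem of Huang \cite{Hua}. Beyond the lisse case, the existence theorems known to us concern algebras of rank one, notably the bosonic ghosts \cite{AW} and $\mathsf L_k(\mathfrak{sl}_2)$ at admissible levels \cite{ACK}. They depend on a list of all simple modules and on explicit constructions of logarithmic modules, such as that of \cite{Ada}. For $\mathfrak{sl}_3$, logarithmic modules are constructed in \cite{ACG}, and the projective covers at level $-3/2$ are described conjecturally in \cite{CRR}. Arakawa, Creutzig and Kawasetsu conjectured that finite length projective covers exist for all affine vertex algebras of principal admissible level \cite[Conjecture 1.1(1)]{ACK}.

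In this paper, we show that admissibility is irrelevant to this problem, and that the problem can be solved for W-algebras at the same time. The property that matters is being \emph{quasi-lisse} \cite{AK}: the associated variety has finitely many symplectic leaves.

We now state the results. Let $\fg$ be a simple Lie algebra, $f\in\fg$ a nilpotent element and $k$ a non-critical level. Let $W_k(\fg,f)$ be the simple W-algebra with its Dynkin grading. For $f=0$, this is the simple affine vertex algebra $\mathsf L_k(\fg)$. Let $T$ be any torus in the adjoint group that centralises an $\mathfrak{sl}_2$-triple of $f$. Denote its Lie algebra by $\fh$ and its character lattice by $\frlat$. Weight modules are taken with respect to $\fh$ and $L_0$. They have finite-dimensional weight spaces, and $L_0$ may have Jordan blocks (see Section \ref{sec:weight}).

\begin{theorem}\label{thm:main}
Suppose that $V=W_k(\fg,f)$ is quasi-lisse.
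\begin{enumerate}
\item Every finitely generated weight $V$-module has finite length.
\item In the category of finitely generated weight modules, every simple module has a projective cover and an injective hull.
\item Let $V=\mathsf L_k(\fg)$ with $k\notin\NN$, and let $T$ be maximal, of rank $\ell$. For each $c\in\fh^*/\frlat$, there is a finite-dimensional $\ZZ^\ell$-graded algebra whose finite-dimensional graded modules form a category equivalent to that of finitely generated weight modules with $\fh$-weights in $c$.
\end{enumerate}
\end{theorem}

The theorem covers all admissible affine vertex algebras and the simple quotients of their non-zero reductions \cite{A15}, so the conjecture above is a special case. It equally covers the non-admissible quasi-lisse algebras, such as those of the Deligne series \cite{AM}; see \cite{ADS} for the classification of quasi-lisse affine vertex algebras. For trivial $T$, it says that the ordinary modules over a quasi-lisse simple W-algebra, with Jordan blocks allowed, form a finite abelian category. Part (c) exhibits the form that is familiar from unrolled small quantum groups.

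The proof neither classifies simple modules nor constructs logarithmic ones. It is based on a general theorem about vertex operator algebras. Put $D=-L_0$ and $\apt=D+\fh_\RR$. For $p\in\apt$, call a weight module \emph{$p$-bounded} if the real parts of the eigenvalues of $p$ on it are bounded above. Thus $D$-bounded means positive energy, and the other points of $\apt$ give its spectral flows by real parameters. We set
\[
\Pi(M)=\{p\in\apt\mid M\text{ is $p$-bounded}\}.
\]

\begin{theorem}\label{thm:general}
Let $V$ be any simple, strongly finitely generated vertex operator algebra with a torus $T$ as in Section \ref{sec:voa}. There is a locally finite hyperplane arrangement in $\apt$ such that the following hold for every simple weight module $L$.
\begin{enumerate}
\item $\Pi(L)$ is non-empty, convex, and a union of finitely many faces.
\item Choose points $p_1,\dots,p_m$, one in each face of $\Pi(L)$. Every finite length weight module $M$ whose head or socle is $L$ has a filtration $M=M_0\supset\dots\supset M_m=0$ in which $M_{j-1}/M_j$ is $p_j$-bounded.
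\item If the twisted Zhu algebras of $V$ satisfy condition \textup{(F)} of Section \ref{sec:zhu}, then \textup{(a)} and \textup{(b)} of Theorem \ref{thm:main} hold for $V$.
\end{enumerate}
\end{theorem}

Condition (F) concerns associative algebras. For W-algebras it follows from the next theorem. We call a category \emph{finite} if it is equivalent to the category of finite-dimensional modules over a finite-dimensional algebra.

\begin{theorem}\label{thm:finite}
Let $A$ be a quotient of the finite W-algebra $U(\al,f)$ of a reductive Lie algebra $\al$, and let $T$ be a torus centralising a triple of $f$ in $\al$. Suppose that the centre of $U(\al)$ has finite-dimensional image in $A$. Then, for each $c\in\fh^*/\frlat$, the $\fh$-semisimple $A$-modules with finite-dimensional weight spaces and weights in $c$ form a finite category.
\end{theorem}

For $f=0$, this applies to the weight modules of Fernando and Mathieu \cite{Fer,Mat} with a fixed central character. With no condition on the centre, there are not enough projectives in general \cite{GS}.

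Several ideas below have predecessors. The study of supports through cones of roots and associated graded modules goes back to Fernando \cite{Fer}. The non-emptiness of $\Pi(L)$ is the analogue of the classification of Futorny and Tsylke \cite{FT} for affine Lie algebras, and of a result of \cite{AKR} in rank one. Lemma \ref{lem:growth} is a quantitative form of the fact that $Y(a,z)w\neq0$ over a simple vertex algebra \cite{DL}. The idea of bounding chains of ideals in a Hamiltonian reduction by the length of a holonomic $D$-module comes from Losev \cite{Los}.

The paper has the following structure. Section \ref{sec:va} fixes the notions of weight module and twisted Zhu algebra. In Section \ref{sec:supports}, we study supports and prove Theorem \ref{thm:general}(a). The rest of that theorem is shown in Section \ref{sec:proj}. Section \ref{sec:finite} is devoted to Theorem \ref{thm:finite}, and Section \ref{sec:w} to Theorem \ref{thm:main}. Two computations with modes are deferred to Appendix \ref{sec:app}.

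\section{Vertex algebras}\label{sec:va}

\subsection{Vertex algebras}\label{sec:voa}

Until the end of Section \ref{sec:proj}, $V=\bigoplus_{\Delta\in\frac12\NN}V_\Delta$ is a simple vertex operator algebra with $V_0=\CC\vac$. We assume that a torus $T$, possibly trivial, acts on $V$ and fixes the conformal vector. We also assume that $\fh=\operatorname{Lie}T$ acts by the zero modes of currents, given by a linear map $\fh\to V_1^T$. The weights of $\fh$ are called \emph{charges}. Finally, we assume that $V$ is strongly generated by homogeneous vectors $a^1,\dots,a^s$, of charges $\alpha_i\in\frlat$ and conformal weights $\Delta_i>0$.

For $a\in V_\Delta$, we write $Y(a,z)=\sum a(n)z^{-n-1}=\sum a_nz^{-n-\Delta}$. Let $\ah=\fh\oplus\CC D$, where $D$ acts on modules as $-L_0$, and let $\delta\in\ah^*$ be dual to $D$. Put $\rlat=\frlat\oplus\frac12\ZZ\delta$. From now on, a \emph{mode} means one of the symbols $a^i_n$. Its \emph{degree} is $\Delta_i$ and its \emph{weight} is
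\[
\wt a^i_n=\alpha_i+n\delta\in\rlat .
\]
Elements of $\rlat$ are regarded as affine functions on $\apt$, with $\delta=1$.

\subsection{Weight modules}\label{sec:weight}

\begin{definition}
A \emph{weight module} is a weak $V$-module $M$ with the following two properties.
\begin{enumerate}[label=\textup{(W\arabic*)}]
\item $\fh$ acts semisimply, and $M$ is the direct sum of finite-dimensional generalised eigenspaces $M(\nu)$, $\nu\in\ah^*$.
\item For each $\nu$, we have $M(\nu+n\delta)=0$ for all large $n\in\frac12\ZZ$.
\end{enumerate}
\end{definition}

Condition (W2) follows from (W1) as soon as some current in $\fh$ has non-zero level (Appendix \ref{sec:app1}). In particular, for $\mathsf L_k(\fg)$ with $k\neq0$ and $T$ maximal, we recover the weight modules of \cite{ACK}.

Weight modules decompose according to the cosets of $\rlat$, so we usually assume that the support $\supp M=\{\nu\mid M(\nu)\neq0\}$ lies in one coset. We shall use the following observation several times.
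\begin{equation}\label{eq:length}
\parbox{0.85\textwidth}{If every simple subquotient of $M$ has a weight in a finite set $\Theta$, then $M$ has length at most $\sum_{\nu\in\Theta}\dim M(\nu)$.}
\end{equation}
It holds because every non-zero module has a simple subquotient.

\subsection{Zhu algebras}\label{sec:zhu}

Let $p=D+\bar p$ be a rational point of $\apt$. Spectral flow along $\bar p$ \cite{Li} turns $p$-bounded modules into positive energy modules twisted by a finite order element of $T$. Let $A_p$ be the corresponding twisted Zhu algebra \cite{DSK}.

If $M\neq0$ is $p$-bounded, with support in one coset, then $\operatorname{Re}\nu(p)$ attains a maximum on $\supp M$. We call it the \emph{height} of $M$. The sum $M_{top}$ of the weight spaces where it is attained is an $A_p$-module. The image of $A_p$ in $\End M_{top}$ is generated by the modes whose weights vanish at $p$.

The condition in Theorem \ref{thm:general}(c) is the following.
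\begin{enumerate}[label=\textup{(F)}]
\item For every rational $p\in\apt$ and every $c\in\fh^*/\frlat$, the $\fh$-semisimple $A_p$-modules with finite-dimensional weight spaces and weights in $c$ form a finite category.
\end{enumerate}

\section{Supports of weight modules}\label{sec:supports}

\subsection{The PBW filtration}\label{sec:pbw}

Let $v$ be a weight vector in a weight module and $\gen v$ the submodule it generates. Let $F_m$ be the span of the vectors $\xi_1\cdots\xi_rv$, where the $\xi_j$ are modes of total degree at most $m$. By strong generation, the operators $b(n)$ with $b\in V_\Delta$ send $F_m$ to $F_{m+\Delta}$. The commutator formula then shows that modes commute on $\gr\gen v$. Hence $\gr\gen v$ is a quotient $\sfS_v$ of the polynomial ring in the modes. We record three consequences.
\begin{enumerate}[label=\textup{(P\arabic*)}]
\item For any total order on the modes, ordered monomials applied to $v$ span $\gen v$.
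\item $\supp\gen v$ consists of the weights $\wt v+\wt\mathsf m$, where $\mathsf m$ runs over the monomials that are non-zero in $\sfS_v$.
\item We have $a^i_n=0$ in $\sfS_v$ for $n\gg0$. So, for each $p\in\apt$, only finitely many modes are both non-zero in $\sfS_v$ and of positive weight at $p$.
\end{enumerate}

Let $\Gamma_v$ be the set of weights of the modes that are not nilpotent in $\sfS_v$. For a weight module $M$, put
\begin{gather*}
\Sigma(M)=\supp M-\tfrac12\NN\delta,\\
R(M)=\{\gamma\in\rlat\mid \nu+\NN\gamma\subset\Sigma(M)\text{ for some }\nu\}.
\end{gather*}
Both sets can only shrink on passing to a subquotient. Every $\gamma\in R(M)$ is non-positive on $\Pi(M)$. Finally, put
\[
J=\{i\mid a^i(-1)^n\vac\neq0\text{ for all }n\geq 0\}.
\]

\begin{lemma}\label{lem:polyhedron}
\begin{enumerate}
\item $\Gamma_v\subset R(\gen v)$, and $\Pi(\gen v)=\{p\in\apt\mid\gamma(p)\leq0\text{ for all }\gamma\in\Gamma_v\}$.
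\item If $i\notin J$, then every mode of $a^i$ is nilpotent in $\sfS_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
The inclusion in (a) follows from (P2). It shows that $\Gamma_v$ is non-positive on $\Pi(\gen v)$. Conversely, let $\Gamma_v$ be non-positive at $p$. The finitely many modes in (P3) are then nilpotent, so $\gen v$ is $p$-bounded by (P2).

If $a^i(-1)^n\vac=0$, then the $n$th power of the Laurent series $\sum_ma^i(m)z^{-m-1}$ over $\sfS_v$ is zero. Its coefficients therefore vanish modulo every prime ideal, which gives (b).
\end{proof}

Among the modes of one generator, only the one with the largest index matters in (a). Hence $\Pi(\gen v)$ is a polyhedron. We shall use Farkas' lemma in the following form: finitely many $\gamma_j\in\rlat$ are simultaneously non-positive at some point of $\apt$, unless a non-negative integral combination of them is a positive multiple of $\delta$.

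\subsection{A convexity theorem}

For a linearly independent subset of $\{\alpha_1,\dots,\alpha_s\}$, consider the index of its integral span in the intersection of $\frlat$ with its real span. Fix a common multiple $d\geq1$ of these indices.

The next lemma says that a ray anywhere in the support of a cyclic module can be moved to the generator, at a cost which is independent of the module.

\begin{lemma}\label{lem:translation}
If $\gamma\in R(\gen v)$, then $\wt v+d\gamma\in\Sigma(\gen v)$.
\end{lemma}

\begin{proof}
By (P2), there are a weight $\nu$ and monomials $\mathsf m_j\neq0$ in $\sfS_v$, for $j\geq0$, such that
\begin{equation}\label{eq:ray}
\wt\mathsf m_j\in\nu+j\gamma+\tfrac12\NN\delta .
\end{equation}
By a diagonal argument, we pass to a subsequence along which the exponent of each mode either is bounded or tends to infinity. Call a mode \emph{large} in the second case. For each generator having a large mode, take its large mode of greatest index. This exists by (P3). Let $\sigma$ be the finite set of these modes.

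Every monomial in $\sigma$ divides some $\mathsf m_j$, so it is non-zero in $\sfS_v$. Therefore
\begin{equation}\label{eq:free}
\wt v+\sum_{\xi\in\sigma}\NN\wt\xi\subset\supp\gen v .
\end{equation}
By (W2) and Farkas' lemma, the polyhedron $P=\{p\in\apt\mid(\wt\xi)(p)\leq0\text{ for }\xi\in\sigma\}$ is non-empty.

Let $p\in P$. Every large mode has non-positive weight at $p$. The finitely many modes in (P3) thus have bounded exponents, and $(\wt\mathsf m_j)(p)$ is bounded above. By \eqref{eq:ray}, we get $\gamma(p)\leq0$.

So $\gamma$ is non-positive on the non-empty polyhedron $P$. By linear programming duality, there are real numbers $c_\xi\geq0$ such that
\[
\sum_{\xi\in\sigma}c_\xi\wt\xi\in\gamma+\RR_{\geq0}\delta .
\]
Taking a basic optimal solution, we may assume that the modes with $c_\xi\neq0$ have linearly independent charges. Then all $dc_\xi$ are integers, and the assertion follows from \eqref{eq:free}.
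\end{proof}

\begin{proposition}\label{prop:chain}
Let $M_1,\dots,M_n$ be weight modules such that $M_{j+1}$ is a subquotient of $M_j$ for all $j$. Suppose that $M_j$ has a simple submodule $L_j$ contained in all its non-zero submodules. Then
\[
\Pi(L_1)\cap\dots\cap\Pi(L_n)\neq\emptyset .
\]
\end{proposition}

\begin{proof}
For every weight vector $v\in M_j$, we have $L_j\subset\gen v$, hence $R(L_j)\subset R(\gen v)$. Lemma \ref{lem:translation} therefore gives
\begin{equation}\label{eq:stable}
\Sigma(M_j)+d\gamma\subset\Sigma(M_j)\qquad(\gamma\in R(L_j)).
\end{equation}
Suppose that the intersection is empty. By Lemma \ref{lem:polyhedron}(a) and Farkas' lemma, we have $\gamma_1+\dots+\gamma_n=m\delta$ with $m>0$, where each $\gamma_j$ is a finite sum of elements of $R(L_j)$.

Take $\nu\in\Sigma(M_n)$ and $t\in\NN$. By \eqref{eq:stable}, we have $\nu+td\gamma_n\in\Sigma(M_n)\subset\Sigma(M_{n-1})$. Next we may add $td\gamma_{n-1}$, and so on. We arrive at $\nu+tdm\delta\in\Sigma(M_1)$ for all $t$, which contradicts (W2).
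\end{proof}

\subsection{The polyhedron of a simple module}

The simplicity of $V$ is used only through the following lemma, which is proved in Appendix \ref{sec:app2}.

\begin{lemma}\label{lem:growth}
Let $M$ be a weight module and $\nu\in\supp M$. There is an integer $C$ such that $\nu\pm\alpha-C\Delta\delta\in\Sigma(M)$ whenever $V$ has a non-zero vector of charge $\alpha$ and conformal weight $\Delta$.
\end{lemma}

The arrangement in Theorem \ref{thm:general} consists of the hyperplanes
\[
\{p\in\apt\mid\alpha_i(p)+n=0\}\qquad(i\in J,\ \alpha_i\neq0,\ n\in\tfrac12\ZZ).
\]
Its \emph{faces} are its relatively open cells of all dimensions. Each contains a rational point.

\begin{proof}[Proof of Theorem \ref{thm:general}(a)]
The set $\Pi(L)$ is non-empty by Proposition \ref{prop:chain} with $n=1$. It is a convex union of faces by Lemma \ref{lem:polyhedron}. For $i\in J$, apply Lemma \ref{lem:growth} to the vectors $a^i(-1)^n\vac$. We get $\pm\alpha_i-C\Delta_i\delta\in R(L)$, so that
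\begin{equation}\label{eq:bounded}
|\alpha_i(p)|\leq C\Delta_i\qquad(p\in\Pi(L),\ i\in J).
\end{equation}
Hence $\Pi(L)$ contains only finitely many faces.
\end{proof}

\section{Projective covers}\label{sec:proj}

\subsection{Filtrations by positive energy modules}

Let $\cW(c)$ be the category of finite length weight modules with charges in $c\in\fh^*/\frlat$. Its $\Hom$-spaces are finite-dimensional. By \cite{Gab}, it is equivalent to the category of finite-dimensional discrete modules over a basic pseudocompact algebra $\cB$. This algebra has a primitive idempotent $e_L$ for each simple object $L$.

The module $\cB e_L$ is the inverse limit of its quotients with head $L$. It is thus finite-dimensional exactly when the objects with head $L$ have bounded length, and then it is a projective cover of $L$. In the same way, $e_L\cB$ is finite-dimensional exactly when the objects with socle $L$ have bounded length, and then its dual is an injective hull of $L$.

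\begin{lemma}\label{lem:path}
If $e_{L_1}\cB e_{L_2}\cB\cdots\cB e_{L_n}\neq0$, then $\Pi(L_1)\cap\dots\cap\Pi(L_n)\neq\emptyset$.
\end{lemma}

\begin{proof}
There are a finite-dimensional $\cB$-module $M_0$ and vectors $u_j\in e_{L_j}M_0$ such that $u_j\in\cB u_{j+1}$ for $j<n$ and $u_1\neq0$. Inductively, let $M_j$ be the quotient of $M_{j-1}$ by a submodule maximal among those not containing the image of $u_j$. The image of $u_{j+1}$ in $M_j$ is non-zero, so the construction continues. Every non-zero submodule of $M_j$ contains the image of $u_j$. The socle of $M_j$ is therefore $L_j$, and Proposition \ref{prop:chain} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}(b)]
Put $M_0=M$ and
\[
M_j=\sum_{S\,:\,p_j\notin\Pi(S)}\cB e_SM_{j-1},
\]
where $S$ runs over simple objects. All composition factors of $M_{j-1}/M_j$ are $p_j$-bounded, hence so is this quotient.

Suppose that $M_m\neq0$. If $M$ has head $L$, then $M=\cB e_LM$. If it has socle $L$, then $e_LM_m\neq0$. In either case, there are simple modules $S_j$ with $p_j\notin\Pi(S_j)$ such that one of
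\[
e_{S_m}\cB\cdots\cB e_{S_1}\cB e_L,\qquad e_L\cB e_{S_m}\cB\cdots\cB e_{S_1}
\]
is non-zero. By Lemma \ref{lem:path}, the set $\Pi(L)\cap\bigcap_j\Pi(S_j)$ is non-empty. It is a union of faces of $\Pi(L)$, so it contains some $p_j$. This contradicts the choice of $S_j$.
\end{proof}

\subsection{Positive energy modules}

For the rest of this section, assume (F). Let $\cW_p(c)$ be the Serre subcategory of $p$-bounded objects in $\cW(c)$. It depends only on the face containing $p$, so we may take $p$ rational.

\begin{proposition}\label{prop:local}
The category $\cW_p(c)$ is finite.
\end{proposition}

\begin{proof}
Call a mode negative, null or positive according to the sign of its weight at $p$. In (P1), place the negative modes on the left and the positive ones on the right. We see that the submodule generated by an $A_p$-submodule $E\subset M_{top}$ is spanned by monomials in negative modes applied to $E$. In particular, it meets $M_{top}$ exactly in $E$.

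It follows, as in Zhu's theorem, that the top space of a simple object is simple and determines that object. By (F), there are finitely many simple objects. Fix a finite set $\Theta$ containing a weight of each of them. We may restrict attention to one coset of $\rlat$.

We show, by induction on the number of simple objects, that every Serre subcategory $\mathcal C$ is finite. Let $L$ be a simple object of $\mathcal C$ of the greatest height $t$. Any $M\in\mathcal C$ with head or socle $L$ has height $t$. Note that there are only finitely many monomials in negative modes, or in positive modes, whose weight has a given value at $p$.

Suppose that $M$ has head $L$. An $A_p$-submodule of $M_{top}$ that is not contained in the radical of $M$ generates $M$, so it equals $M_{top}$. Hence $M_{top}$ has a simple head. By (F), its length is bounded independently of $M$, and so is the dimension of each of its weight spaces. Since $M$ is spanned by monomials in negative modes applied to $M_{top}$, each $\dim M(\nu)$ is bounded independently of $M$. By \eqref{eq:length}, the length of $M$ is bounded.

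Suppose that $M$ has socle $L$. A non-zero $A_p$-submodule of $M_{top}$ generates a submodule containing $L$, so it contains $L_{top}$. Hence $M_{top}$ has a simple socle, and its weight multiplicities are again bounded. If $0\neq w\in M(\nu)$, then $\gen w\supset L_{top}$. By (P1), some monomial in positive modes sends $w$ to a non-zero vector of $M_{top}$. Thus $M(\nu)$ embeds in a fixed finite sum of weight spaces of $M_{top}$. As before, the length of $M$ is bounded.

Let $\cB'$ be the pseudocompact algebra of $\mathcal C$. We have shown that $\cB'e_L$ and $e_L\cB'$ are finite-dimensional, hence so is the ideal $\cB'e_L\cB'$. The quotient by this ideal is the algebra of the Serre subcategory generated by the other simple objects. It is finite-dimensional by induction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}(c)}

We first show that a cyclic weight module $\gen v$ has finite length. Let $S$ be a simple subquotient. By Lemma \ref{lem:polyhedron}, the polyhedron $\Pi(S)$ is defined by inequalities $\alpha_i(p)+n_i\leq0$, with $i$ in a subset of $J$ and $\alpha_i+n_i\delta\in R(S)\subset R(\gen v)$. Lemma \ref{lem:translation} gives
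\[
\wt v+d\alpha_i+dn_i\delta\in\Sigma(\gen v).
\]
By (W2), we have $n_i\leq N$ for a constant $N>0$ independent of $S$.

Hoffman's inequality \cite{Hof} bounds the distance from a point to a non-empty polyhedron by a constant times the largest violation of its defining inequalities at that point. The constant depends only on the linear parts of the inequalities. Applying this at the point $D$, we see that $\Pi(S)$ meets a fixed ball. The ball meets finitely many faces. By Proposition \ref{prop:local}, there are finitely many possibilities for $S$, and $\gen v$ has finite length by \eqref{eq:length}. Hence finitely generated weight modules have finite length.

Next, let $S$ and $S'$ be simple objects of $\cW(c)$ with $\Ext^1(S,S')\neq0$. By Lemma \ref{lem:path}, there is a point $p\in\Pi(S)\cap\Pi(S')$. All extensions between $S$ and $S'$ then lie in $\cW_p(c)$. By Theorem \ref{thm:general}(a) and Proposition \ref{prop:local}, for each $S$ we have
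\begin{equation}\label{eq:ext}
\sum_{S'}\bigl(\dim\Ext^1(S,S')+\dim\Ext^1(S',S)\bigr)<\infty .
\end{equation}

Now fix $L$, and let $M$ have head or socle $L$. By Theorem \ref{thm:general}(b), the Loewy length of $M$ is at most the sum of the Loewy lengths of the finite categories $\cW_{p_j}(c)$. By \eqref{eq:ext} and induction, each radical layer of $M$ (respectively, each socle layer) has length bounded independently of $M$. So $M$ has bounded length. Therefore $L$ has a projective cover and an injective hull. \qed

\section{Weight modules over finite W-algebras}\label{sec:finite}

\subsection{Finite W-algebras}

Let $\al$ be the Lie algebra of a connected reductive group containing $T$, and put $U=U(\al)$. The triple of $f$ gives a grading $\al=\bigoplus_{j\in\frac12\ZZ}\al_j$ with $f\in\al_{-1}$. Let $\am$ be the sum of $\al_{\geq1}$ and a $T$-stable Lagrangian subspace of $\al_{1/2}$. Let $\psi$ be the character $(f|\cdot)$ of $\am$. Then
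\[
W=U(\al,f)=\End_U\bigl(U\otimes_{U(\am)}\CC_\psi\bigr)^{op}.
\]
This algebra contains $\fh$ and the centre $Z$ of $U$.

We use Skryabin's theorem \cite{Pre}. It states that taking $\psi$-eigenvectors of $\am$ is an equivalence $\Wh$ from the category of $\al$-modules on which $\am-\psi$ acts locally nilpotently to the category of $W$-modules.

Fix $c\in\fh^*/\frlat$. For a quotient $A$ of $W$, put
\[
\dot A=\bigoplus_{\mu\in c}A\Big/\sum_{h\in\fh}A(h-\mu(h)),
\]
and let $1_\mu$ be the class of $1$ in the summand indexed by $\mu$. This is an algebra with orthogonal idempotents $1_\mu$. The $\fh$-semisimple $A$-modules $E$ with weights in $c$ are the $\dot A$-modules with $E=\bigoplus_\mu1_\mu E$.

\subsection{A holonomic bimodule}

\begin{proposition}\label{prop:bimodule}
If $Z$ has finite-dimensional image in $A$, then $\dot A$ has finite length as a bimodule over itself.
\end{proposition}

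\begin{proof}
For a character $\zeta$ of $Z$, let $U_\zeta$ and $W_\zeta$ be the central quotients. A composition series of the image of $Z$ filters $\dot A$ by finitely many quotients of the $\dot W$-bimodules $\dot W_\zeta$. So we may assume that $A=W_\zeta$.

Let $K=T\ltimes\exp\am$, with Lie algebra $\ak=\fh\oplus\am$. Extend $\psi$ to a character $\theta$ of $\ak$ with $\theta|_{\fh}\in c$. Let $\cO_\theta=\CC[K]\otimes\CC_\theta$, where $\ak$ acts on $\CC[K]$ by left translation. Put
\[
\cN=U_\zeta\otimes_{U(\ak)}\cO_\theta .
\]
This is a left $U$-module. It has a commuting right action of $y\in\al$, given by
\[
(u\otimes\phi)\,y=\sum_iuy_i\otimes\phi_i\phi,\qquad\text{where}\quad\operatorname{Ad}_gy=\sum_i\phi_i(g)y_i\quad(g\in K).
\]
In other words, $\cN$ is the Bernstein functor for $K$ applied to the right action on $U_\zeta$; see \cite{MP}.

\emph{The bimodule $\cN$ has finite length.} Regard $U$-bimodules as $\al\oplus\al$-modules, and let $X$ be the flag variety of $\al\oplus\al$. Choose a sheaf $\mathcal D$ of twisted differential operators on $X$, with dominant parameter, whose central character is that of the bimodule $U_\zeta$. By \cite{BB}, the global sections functor is exact on $\mathcal D$-modules and sends simple modules to simple modules or zero. Moreover, $U_\zeta=\Gamma(X,\mathcal M)$ for its localisation $\mathcal M$. The module $\mathcal M$ is coherent and equivariant for the diagonal group, which has finitely many orbits. Hence it is holonomic.

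Let $K$ act on the second factor of $X$. Pull $\mathcal M$ back along the action map $K\times X\to X$, and tensor with the rank one connection on $K$ defined by $\theta$. The direct image of the result along the projection $K\times X\to X$ is computed by the de Rham complex of $K$. Since $K$ is affine, this is the Chevalley--Eilenberg complex of $\ak$ with coefficients in $\mathcal M\otimes\cO_\theta$. Its top cohomology is the sheaf of coinvariants, up to a twist by a character of $K$ which is absorbed in $\CC[K]$. By exactness of $\Gamma$, the global sections of this sheaf are $\cN$. All these operations preserve holonomicity \cite[Chapter 3]{HTT}, so $\cN$ has finite length.

\emph{The Whittaker vectors of $\cN$.} Consider first $\tilde\cN=U\otimes_{U(\ak)}\cO_\theta$. The left action of $\am-\psi$ on it is locally nilpotent. By the formula above, the right action of $\am-\psi$ is by right translation on $\CC[K]$, so it is locally nilpotent too. The algebra $U$ is free over $U(\ak)$, and $\CC[K/\exp\am]=\CC[T]$. The $\psi$-eigenvectors for the right action therefore form the left module
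\[
\bigoplus_{\mu\in c}U\otimes_{U(\ak)}\CC_{\mu,\psi},
\]
where $\CC_{\mu,\psi}$ is the character of $\ak$ extending $\mu$ and $\psi$. Since $\Wh$ is exact, the $\psi$-eigenvectors for the left action on this module form $\dot W$. Now $\cN$ is the cokernel of the multiplication by generators of $\ker\zeta$ on $\tilde\cN$. By exactness again, the two-sided eigenvectors in $\cN$ form the left $W$-module $\dot W_\zeta$.

Skryabin's theorem for $\al\oplus\al$ now shows that $\dot W_\zeta$ has finite length as a module over $W\otimes W'$. Here $W'$ is the W-algebra of the second summand, and it acts by endomorphisms of the left $W$-module. Any such endomorphism $\varphi$ satisfies $\varphi(w)=w\,\varphi(1_\mu)$ for $w\in\dot W_\zeta1_\mu$, so it preserves every two-sided ideal. Hence the two-sided ideals of $\dot W_\zeta$ are $W\otimes W'$-submodules, and the proposition follows.
\end{proof}

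\subsection{Proof of Theorem \ref{thm:finite}}

Let $\mathcal C$ be the category in question. The annihilators in $\dot A$ of its objects are closed under finite intersections. By Proposition \ref{prop:bimodule}, there is a least one, say the annihilator $I$ of $E_0\in\mathcal C$. Put $B=\dot A/I$.

The space $1_\mu B1_{\mu'}$ embeds in $\Hom(1_{\mu'}E_0,1_\mu E_0)$, so it is finite-dimensional. Thus $B1_\mu$ belongs to $\mathcal C$. It represents the exact functor $E\mapsto1_\mu E$, so it is projective.

Let $E_1,\dots,E_n$ be pairwise non-isomorphic simple objects, and choose $\mu$ with $1_\mu E_n\neq0$. The non-zero spaces among the $1_\mu E_i$ are pairwise non-isomorphic simple modules over $1_\mu B1_\mu$. Hence some element of $B$ kills $E_1,\dots,E_{n-1}$ but not $E_n$. By Proposition \ref{prop:bimodule} again, there are only finitely many simple objects.

Choose a finite set $\Theta$ containing a weight of each simple object. As in \eqref{eq:length}, all objects have finite length. The module $\bigoplus_{\mu\in\Theta}B1_\mu$ is a projective generator with a finite-dimensional endomorphism algebra. Hence $\mathcal C$ is finite. \qed

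\section{Quasi-lisse W-algebras}\label{sec:w}

\subsection{Proof of Theorem \ref{thm:main}}

Let $x$ be the Dynkin element of $f$, so that $[x,f]=-f$. Let $\mathcal S_f$ be the Slodowy slice. The universal W-algebra $W^k(\fg,f)$ is strongly generated by fields indexed by a basis of $\fg^f$, and it contains the currents of $\fh$ \cite{KW}. Hence $V=W_k(\fg,f)$ is as in Section \ref{sec:voa}.

The associated variety $X_V$ is a closed conic Poisson subvariety of $\mathcal S_f$ \cite{DSK,A15}. Invariant polynomials on $\fg$ are constant on its symplectic leaves. If $V$ is quasi-lisse, they take finitely many values on $X_V$. Since $X_V$ is conic, it then consists of nilpotent elements.

Let $p=D+\bar p$ be rational, and let $\al\subset\fg$ be the centraliser of $\exp(2\pi\sqrt{-1}(x+\bar p))$. It is reductive, and it contains $\fh$ and the triple of $f$. We use the following description of twisted Zhu algebras \cite{DSK,Gen}.
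\begin{itemize}
\item The twisted Zhu algebra of $W^k(\fg,f)$ at $p$ is $U(\al,f)$, as a filtered algebra. The zero modes of the currents of $\fh$ correspond to $\fh\subset U(\al,f)$, up to additive constants.
\item The natural surjection from the $C_2$-algebra onto the associated graded of this Zhu algebra is the restriction map $\CC[\mathcal S_f]\to\CC[\mathcal S_f\cap\al]$.
\end{itemize}
For $f=0$, these statements amount to the PBW theorem. In general, the twisted Zhu algebra of the BRST complex of $W^k(\fg,f)$ is the BRST complex of $U(\al,f)$. The resulting map sends the generators indexed by $\al^f$, whose ordered monomials span the Zhu algebra, to PBW generators of $U(\al,f)$.

Consequently, $A_p$ is a quotient of $U(\al,f)$, and $\operatorname{Spec}\gr A_p$ lies in $X_V\cap\al$. It is thus a Poisson subvariety of the intersection of $\mathcal S_f\cap\al$ with the nilpotent cone of $\al$, and it has finitely many symplectic leaves. By Losev's appendix to \cite{ES}, a filtered algebra with this property has finitely many prime ideals, all of them primitive. The centre of $U(\al)$ acts by scalars modulo each of them, and a product of prime ideals is zero. So this centre has finite-dimensional image in $A_p$.

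Theorem \ref{thm:finite} now gives (F). Parts (a) and (b) of Theorem \ref{thm:main} follow from Theorem \ref{thm:general}(c).

It remains to prove (c). We take root vectors and a basis of $\fh$ as generators. The level $k$ is rational, since otherwise the universal affine vertex algebra is simple \cite{GK} and $X_V=\fg^*$. For a long root $\alpha$, we have
\[
f_\alpha(1)^ne_\alpha(-1)^n\vac=n!\,k(k-1)\cdots(k-n+1)\vac\neq0 .
\]
Hence the long root vectors are indexed by $J$. By \eqref{eq:bounded}, every $\Pi(L)$ is bounded.

Let $\Lambda\cong\ZZ^\ell$ be the lattice of elements $u$ of the coroot lattice with $k(u|\cdot)\in\frlat$. The spectral flows $\sigma^u$ define an action of $\Lambda$ on $\cW(c)$, and $\Pi(\sigma^uL)=\Pi(L)+u$. As $\Pi(L)$ is bounded and non-empty, the action on isomorphism classes of simple objects is free. It has finitely many orbits, by Proposition \ref{prop:local}, because $\apt/\Lambda$ is compact.

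Let $P$ be the sum of the projective covers of representatives of these orbits. It has finite length, so the $\Lambda$-graded algebra $\bigoplus_{u\in\Lambda}\Hom(\sigma^uP,P)$ is finite-dimensional. The modules $\sigma^uP$ form a set of projective generators. Therefore $M\mapsto\bigoplus_u\Hom(\sigma^uP,M)$ is an equivalence from $\cW(c)$ to the category of finite-dimensional graded right modules over this algebra. \qed

\subsection{Relaxed highest weight modules and open problems}

Let $L$ be a simple relaxed highest weight module with a cuspidal top space over a quasi-lisse $\mathsf L_k(\fg)$, as in \cite{K}. Then $R(L)$ contains all roots of $\fg$, so $\Pi(L)=\{D\}$. By Theorem \ref{thm:general}(b), the projective cover of $L$ among all weight modules has positive energy. In general, the number of faces of $\Pi(L)$ bounds the number of positive energy layers needed to build the projective cover.

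Two questions are not settled here. First, we have not proved (F) for an arbitrary quasi-lisse vertex operator algebra. For trivial $T$, it asks that the Zhu algebra have a least ideal of finite codimension. This is closely related to the finite length problem for regular bimodules studied in \cite{Los}. By Theorem \ref{thm:general}, condition (F) is all that is needed to extend Theorem \ref{thm:main}(a) and (b) to every simple quasi-lisse algebra. Second, we do not give generators and relations for the algebras in Theorem \ref{thm:main}(c), and we make no claim about the comparison with quantum groups in \cite[Conjecture 1.1(2)]{ACK}.

\appendix
\section{Proofs}\label{sec:app}

\subsection{The condition (W2)}\label{sec:app1}

Suppose that $M$ satisfies (W1), and that $[h_m,h_n]=m\kappa\,\delta_{m+n,0}$ with $\kappa\neq0$ for some $h\in\fh$. We show that (W2) holds.

Let $w$ be a weight vector and $n>0$. Suppose that $h_n^mw\neq0$ for all $m$. The vectors $h_{-nm}h_n^mw$ all have the weight of $w$. Applying the operators $h_{nm}$, we see that those with $m$ large are linearly independent. This contradicts (W1), so $h_n$ is locally nilpotent.

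Now fix $\nu$, take $n$ so large that $h_nM(\nu)=0$, and let $w\in M(\nu+n\delta)$. Then $h_nh_{-n}w=0$, whence
\[
h_{-n}h_n^mw=-mn\kappa\,h_n^{m-1}w\qquad(m\geq1).
\]
Since $h_n^mw=0$ for large $m$, descending induction gives $w=0$. Applying this to $\nu$ and to $\nu+\delta/2$, we obtain (W2).

\subsection{Proof of Lemma \ref{lem:growth}}\label{sec:app2}

Let $a\neq0$ have charge $\alpha$ and conformal weight $\Delta$. Since $V$ is simple, $\vac\in\gen a$. Apply (P1) to the module $V$, placing the modes that lower conformal weight on the right and those that raise it on the left. We find generators $b^1,\dots,b^r$ and integers $j_l\geq0$ such that
\[
b^r(j_r)\cdots b^1(j_1)a=\lambda\vac,\qquad\lambda\neq0,
\]
where each factor lowers the conformal weight by at least $1/2$. Thus $r\leq2\Delta$, and $\sum_lj_l$ is at most a fixed multiple of $\Delta$. The charges of the $b^l$ add up to $-\alpha$.

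For integers $m_1,\dots,m_r$, put
\[
B_l=\sum_{i=0}^{j_l}\binom{j_l}{i}(-z)^{j_l-i}\,b^l(m_l+i).
\]
The Borcherds identity gives
\[
[B_l,Y(a',z)]=\sum_{i\geq0}\binom{m_l}{i}z^{m_l-i}\,Y\bigl(b^l(j_l+i)a',z\bigr)\qquad(a'\in V).
\]
When this is iterated, every term containing some $i>0$ involves a vector of negative conformal weight, and so vanishes. Hence
\begin{equation}\label{eq:nested}
[B_r,\dots[B_1,Y(a,z)]\dots]=\lambda z^{m_1+\dots+m_r}\operatorname{id}_M .
\end{equation}

Choose $w\in M(\nu)$ and a functional $w^*$ on $M$ that vanishes on the other weight spaces, with $w^*(w)\neq0$. There is an integer $N$ such that, for every generator $b$,
\[
b(m)w=0\quad(m\geq N),\qquad w^*\circ b(m)=0\quad(m\leq-N).
\]
The second condition can be met because of (W2). We make two choices of the $m_l$. For both of them, every monomial in the expansion of a product of $B_1,\dots,B_r$ changes the conformal weight by at most $C\Delta$ in absolute value. Here $C$ is an integer depending only on $N$ and $V$.

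First take $m_l=N$. Then every $B_l$ kills $w$, and \eqref{eq:nested} gives $B_r\cdots B_1Y(a,z)w=\lambda z^{rN}w$. Some coefficient of $Y(a,z)w$ is therefore sent to a non-zero vector of $M(\nu)$ by one of these monomials. This shows that $\nu+\alpha-C\Delta\delta\in\Sigma(M)$.

Next take $m_l=-N-j_l$. Then $w^*\circ B_l=0$ for all $l$, and \eqref{eq:nested} gives $w^*\bigl(Y(a,z)B_1\cdots B_rw\bigr)\neq0$. Hence $B_1\cdots B_rw\neq0$, which shows that $\nu-\alpha-C\Delta\delta\in\Sigma(M)$. \qed

\begin{thebibliography}{99}

\bibitem{Ada} D.~Adamovi\'c, Realizations of simple affine vertex algebras and their modules: the cases $\widehat{sl(2)}$ and $\widehat{osp(1,2)}$, Comm. Math. Phys. 366 (2019).

\bibitem{ACG} D.~Adamovi\'c, T.~Creutzig and N.~Genra, Relaxed and logarithmic modules of $\widehat{\mathfrak{sl}_3}$, Math. Ann. 389 (2024).

\bibitem{ADS} D.~Adamovi\'c, X.~Dai and K.~Sun, Classification of quasi-lisse simple affine vertex algebras, arXiv:2611.12723.

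\bibitem{AKR} D.~Adamovi\'c, K.~Kawasetsu and D.~Ridout, Weight module classifications for Bershadsky--Polyakov algebras, Commun. Contemp. Math. 26 (2024).

\bibitem{AW} R.~Allen and S.~Wood, Bosonic ghostbusting: the bosonic ghost vertex algebra admits a logarithmic module category with rigid fusion, Comm. Math. Phys. 390 (2022).

\bibitem{A15} T.~Arakawa, Associated varieties of modules over Kac--Moody algebras and $C_2$-cofiniteness of W-algebras, Int. Math. Res. Not. (2015).

\bibitem{ACK} T.~Arakawa, T.~Creutzig and K.~Kawasetsu, Weight representations of affine Kac--Moody algebras and small quantum groups, arXiv:2311.10233.

\bibitem{AK} T.~Arakawa and K.~Kawasetsu, Quasi-lisse vertex algebras and modular linear differential equations, Progr. Math. 326 (2018).

\bibitem{AM} T.~Arakawa and A.~Moreau, Joseph ideals and lisse minimal W-algebras, J. Inst. Math. Jussieu 17 (2018).

\bibitem{BB} A.~Beilinson and J.~Bernstein, Localisation de $\mathfrak g$-modules, C. R. Acad. Sci. Paris 292 (1981).

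\bibitem{CR} T.~Creutzig and D.~Ridout, Modular data and Verlinde formulae for fractional level WZW models II, Nuclear Phys. B 875 (2013).

\bibitem{CRR} T.~Creutzig, D.~Ridout and M.~Rupert, A Kazhdan--Lusztig correspondence for $L_{-3/2}(\mathfrak{sl}_3)$, arXiv:2112.13167.

\bibitem{DSK} A.~De Sole and V.~Kac, Finite vs affine W-algebras, Jpn. J. Math. 1 (2006).

\bibitem{DL} C.~Dong and J.~Lepowsky, Generalized vertex algebras and relative vertex operators, Progr. Math. 112, Birkh\"auser, 1993.

\bibitem{ES} P.~Etingof and T.~Schedler, Poisson traces and $D$-modules on Poisson varieties, with an appendix by I.~Losev, Geom. Funct. Anal. 20 (2010).

\bibitem{Fer} S.~Fernando, Lie algebra modules with finite-dimensional weight spaces I, Trans. Amer. Math. Soc. 322 (1990).

\bibitem{FT} V.~Futorny and A.~Tsylke, Classification of irreducible nonzero level modules with finite-dimensional weight spaces for affine Lie algebras, J. Algebra 238 (2001).

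\bibitem{Gab} P.~Gabriel, Des cat\'egories ab\'eliennes, Bull. Soc. Math. France 90 (1962).

\bibitem{Gen} N.~Genra, Twisted Zhu algebras, preprint (2024).

\bibitem{GK} M.~Gorelik and V.~Kac, On simplicity of vacuum modules, Adv. Math. 211 (2007).

\bibitem{GS} D.~Grantcharov and V.~Serganova, Category of $\mathfrak{sp}(2n)$-modules with bounded weight multiplicities, Mosc. Math. J. 6 (2006).

\bibitem{Hof} A.~Hoffman, On approximate solutions of systems of linear inequalities, J. Res. Nat. Bur. Standards 49 (1952).

\bibitem{HTT} R.~Hotta, K.~Takeuchi and T.~Tanisaki, $D$-modules, perverse sheaves, and representation theory, Progr. Math. 236, Birkh\"auser, 2008.

\bibitem{Hua} Y.-Z.~Huang, Cofiniteness conditions, projective covers and the logarithmic tensor product theory, J. Pure Appl. Algebra 213 (2009).

\bibitem{KW} V.~Kac and M.~Wakimoto, Quantum reduction and representation theory of superconformal algebras, Adv. Math. 185 (2004).

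\bibitem{K} K.~Kawasetsu, Relaxed highest-weight modules III: Character formulae, arXiv:2003.10148.

\bibitem{Li} H.~Li, The physics superselection principle in vertex operator algebra theory, J. Algebra 196 (1997).

\bibitem{Los} I.~Losev, Bernstein inequality and holonomic modules, Adv. Math. 308 (2017).

\bibitem{Mat} O.~Mathieu, Classification of irreducible weight modules, Ann. Inst. Fourier 50 (2000).

\bibitem{MP} D.~Mili\v ci\'c and P.~Pand\v zi\'c, Equivariant derived categories, Zuckerman functors and localization, Progr. Math. 158 (1998).

\bibitem{Pre} A.~Premet, Special transverse slices and their enveloping algebras, with an appendix by S.~Skryabin, Adv. Math. 170 (2002).

\end{thebibliography}

\end{document}
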